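\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Local pictures on the scale of topology are never singular}
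\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the conjecture of Meeks, P\'erez and Ros that singular minimal laminations do not occur in their Local Picture Theorem on the Scale of Topology: the blow-up limit is always a properly embedded minimal surface in $\R^3$ or a minimal parking garage structure. We also remove the genus bound from the compactness theorem for uniformly locally simply connected minimal surfaces in $\R^3$. Both results follow from a halfspace theorem, which prevents a minimal surface from spiraling into a plane along any number of helicoidal columns.
\end{abstract}

\section{Introduction.}

The subject of this paper is the shape of an embedded minimal surface at places where its injectivity radius is very small. Meeks, P\'erez and Ros~\cite{mpr14} rescaled such a surface around points of almost-minimal injectivity radius and found three possible limits: a properly embedded minimal surface in $\R^3$, a minimal parking garage structure, and a singular minimal lamination of $\R^3$ with a nonflat leaf. They conjectured that the third one never occurs. We prove this conjecture.

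We write $B_N(p,r)$ for a metric ball in a Riemannian manifold $N$, $\B(p,r)$ for a ball in $\R^3$, and $\B(r)=\B(\vec 0,r)$. The injectivity radius function of a surface $M$ is $I_M$, and $|A|$ is the norm of its second fundamental form. The remaining terminology is recalled in Section~\ref{secprelim}.

\begin{theorem}[Local Picture on the Scale of Topology]\label{thmmain}
Let $M$ be a complete, embedded minimal surface with injectivity radius zero in a homogeneously regular three-manifold $N$. There are points $p_n\in M$ with $\ve_n=n\,I_M(p_n)\to 0$ for which the following hold, where $\lambda_n=1/I_M(p_n)$ and $M_n$ is the closure of the component of $M\cap B_N(p_n,\ve_n)$ through $p_n$.
\begin{enumerate}[1.]
\item $M_n$ is compact, $\partial M_n\subset\partial B_N(p_n,\ve_n)$, and $M_n\subset B_M(p_n,r_nI_M(p_n))$ for a number $r_n$ that depends only on $n$.
\item $\lambda_nI_M\geq 1-\frac1n$ on $M_n$.
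\item The balls $\lambda_nB_N(p_n,\ve_n)$ converge to $\R^3$, with $p_n$ corresponding to $\vec 0$.
\end{enumerate}
Moreover, exactly one of the following \emph{two} alternatives holds.
\begin{enumerate}[1.]
\setcounter{enumi}{3}
\item The $\lambda_nM_n$ converge smoothly on compact sets, with multiplicity one, to a connected, properly embedded minimal surface $M_\infty\subset\R^3$ with $I_{M_\infty}\geq I_{M_\infty}(\vec 0)=1$.
\item The $\lambda_nM_n$ converge to a minimal parking garage structure on $\R^3$. It has at least two columns, and any two columns are at distance at least $1$.
\end{enumerate}
\end{theorem}

Items 1--3 and the descriptions in items 4 and 5 are due to Meeks, P\'erez and Ros. What is new is that there is no other alternative. The same argument gives a compactness theorem with no hypothesis on the genus.

\begin{theorem}\label{thmcomp}
Let $M_n\subset\ov{\B}(R_n)$ be a uniformly locally simply connected sequence of compact, embedded minimal surfaces with $\partial M_n\subset\partial\B(R_n)$ and $R_n\to\infty$. Then a subsequence converges in one of the following ways.
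\begin{enumerate}[1.]
\item With locally bounded curvature, to a possibly empty lamination by parallel planes.
\item Smoothly and with multiplicity one, to a connected, nonflat, properly embedded minimal surface.
\item To a minimal parking garage structure on $\R^3$.
\end{enumerate}
\end{theorem}

Both theorems are consequences of the next one.

\begin{theorem}[Halfspace Theorem]\label{thmhalf}
Let $h_0,r_0>0$, let $P=\{x_3=0\}$, and let $W\subset P$ be a possibly empty set whose points are at distance at least $r_0$ from each other. Let $\Sigma$ be a minimal surface, properly embedded in the open slab $\{0<x_3<h_0\}$, such that:
\begin{enumerate}[{\rm (H1)}]
\item $\Sigma\cup(P-W)$ is a minimal lamination of $\{x_3<h_0\}-W$, and $P\subset\ov\Sigma$.
\item Every simple closed curve in $\Sigma$ of diameter less than $r_0$ bounds a disk in $\Sigma$.
\end{enumerate}
Then $\Sigma\cap\{x_3<\de\}$ is a union of horizontal planes, for some $\de>0$.
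\end{theorem}

Theorem~\ref{thmcomp} was proved by Colding and Minicozzi for disks~\cite{cm23,cm26} and for surfaces of bounded genus~\cite{cm25}; see also~\cite{mpr11}. Bounded genus allows at most two singular points on a limit plane. Without a genus bound, it was shown in~\cite[Propositions 4.18 and 4.23]{mpr14} that a singular limit cannot have a plane with exactly one singular point, nor a plane with finitely many singular points whose handedness adds up to zero. The other finite configurations, and all the infinite ones, were left open, and the singular alternative still appears in the recent survey~\cite[Theorem 4.14]{pe}. Our proof does not depend on the number of singular points or on their handedness.

The idea is the following. Near $P$, the surface $\Sigma$ consists of almost horizontal sheets joined along helicoidal columns. Let $X(p)$ be the sum of the upward unit normals of the two sheets just below $p$. Away from the columns we have $\Div X\geq0$ and $X_3\leq2$, and $X\to2e_3$ at $P$. Since the plane is parabolic, a field with these properties everywhere would be vertical. The main work is to show that the columns absorb too little flux to spoil this argument. The flux absorbed by one turn of a column is essentially quadratic in two holomorphic periods. We bound these periods, with a small constant, by $\Div X$ and $2-X_3$ on the surrounding sheets.

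Translating the normal of a minimal graph vertically is the classical calibration argument, and parabolicity of the plane also underlies the proof in~\cite{cmdist} of the Hoffman--Meeks halfspace theorem~\cite{hm10}. Our description of the columns follows~\cite{me25} and~\cite[Lemmas 4.25 and 4.26]{mpr14}. The estimates for multivalued graphs in Section~\ref{subsheets} are modeled on those in~\cite{cm26,cm21}.

The paper is organized as follows. Section~\ref{secprelim} states the results that we quote. Section~\ref{seccol} describes the columns, and Section~\ref{sechalf} proves Theorem~\ref{thmhalf}. Theorems~\ref{thmmain} and~\ref{thmcomp} are deduced in Section~\ref{secmain}, and Section~\ref{secapp} contains two applications.

\section{Preliminaries.}\label{secprelim}

A three-manifold is \emph{homogeneously regular} if its geodesic balls of some fixed radius are uniformly $C^2$-close to Euclidean balls in exponential coordinates. The leaves of a minimal lamination have locally bounded curvature. When we say that a sequence converges to a lamination outside a closed set $\Delta$, we mean that the curvature is locally bounded outside $\Delta$, that it blows up at each point of $\Delta$, and that the local sheets converge smoothly to the leaves outside $\Delta$.

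\begin{definition}\label{defulsc}
A sequence of surfaces $M_n$ is \emph{uniformly locally simply connected} if there is $r_0>0$ such that every ball of radius $r_0$ meets $M_n$ in disks with boundary on the sphere, for $n$ large depending on the ball. The sequence has \emph{locally positive injectivity radius} in an open set if each point of that set has a neighborhood on which the $I_{M_n}$ are bounded below by a positive constant, for $n$ large. The sequence converges to a \emph{minimal parking garage structure} if it converges to a foliation of $\R^3$ by parallel planes outside a nonempty, locally finite family of lines orthogonal to the planes, called its columns.
\end{definition}

\begin{theorem}[Colding--Minicozzi, Meeks, Meeks--Rosenberg]\label{thmdisks}
Let $\Sigma_k\subset\ov\B(R_k)$, $R_k\to\infty$, be compact, embedded minimal surfaces whose components are disks with boundary in $\partial\B(R_k)$. Suppose that $|A|\geq\frac12$ somewhere in $\Sigma_k\cap\B(2)$. Then, for $k$ large, only one component meets $\B(2)$. A subsequence converges either smoothly with multiplicity one to a helicoid, or to a foliation by parallel planes outside a single line orthogonal to them.
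\end{theorem}

Indeed, by~\cite[Corollary 0.4]{cm23} only one component meets any given large ball. If the curvature blows up somewhere, one applies~\cite[Theorem 0.1]{cm23} and~\cite{me25}. Otherwise the limit has a nonflat leaf. This leaf has multiplicity one and is simply connected, so it is a helicoid by~\cite{cm35,mr8}.

\begin{theorem}[{\cite[Theorem 0.2]{cm22}}]\label{thmext}
Given $\ve>0$, there are $C_1,C_2$ with the following property. Let $\Sigma\subset\ov\B(R)$ be an embedded minimal disk through $\vec 0$ with $\partial\Sigma\subset\partial\B(R)$, and suppose that $|A|\geq C_1/r$ somewhere in $\Sigma\cap\B(r)$, where $r<R$. Then, after a rotation, $\Sigma\cap\{x_3^2\leq\ve^2(x_1^2+x_2^2)\}$ contains a $2$-valued graph with gradient at most $\ve$ over the annulus $\{2r\leq|(x_1,x_2)|\leq R/C_2\}$.
\end{theorem}

The next statement is part of the first structure theorem in~\cite{mpr11} (items 4 and 6 of Theorem~1.4 in the arXiv version).

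\begin{theorem}[Meeks--P\'erez--Ros]\label{thmstr}
Let $W\subset\R^3$ be closed and countable, and let $M_n$ be embedded minimal surfaces, possibly with boundary, with locally positive injectivity radius in $\R^3-W$. Then a subsequence converges in $\R^3-W$ to a minimal lamination $\cL$ outside a relatively closed set $\Delta$, and:
\begin{enumerate}[1.]
\item The closure of each flat leaf is a plane. Every point of $\Delta$ lies in such a plane, and this plane meets $\Delta$ in a countable set.
\item The convergence to a nonflat leaf has multiplicity one. Either this leaf is the only leaf and is proper in $\R^3-W$, or it has infinite genus and $\cL$ also has a flat leaf.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{mpr10}}]\label{thmrem}
A minimal lamination of a punctured ball $\B(p,r)-\{p\}$ on which $|A|(x)\,|x-p|$ is bounded extends to a minimal lamination of $\B(p,r)$.
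\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1, Propositions 4.20 and 4.30]{mpr14}}]\label{thmsource}
Theorem~\ref{thmmain} holds if the following third alternative is allowed.
\begin{enumerate}[1.]
\setcounter{enumi}{5}
\item The sequence $\lambda_nM_n$ is uniformly locally simply connected. It converges outside a nonempty closed set $\Delta$ to a minimal lamination with a nonflat leaf. The closures of the flat leaves are horizontal planes whose union contains $\Delta$, and in each of these planes the points of $\Delta$ are at distance at least $1$ from each other.
\end{enumerate}
\end{theorem}

The uniform local simple connectivity in item~6 is property (ULSC) in~\cite[Section 4.3]{mpr14}.

\section{Helicoidal columns near a limit plane.}\label{seccol}

In this section and the next one, $\Sigma$ satisfies the hypotheses of Theorem~\ref{thmhalf}, and we may assume that $r_0<h_0/2$. We write $z=x_1+ix_2$. Since $\Sigma$ is properly embedded in a slab, it has a unit normal $\bN$. Let $g=(\bN_1+i\bN_2)/(1-\bN_3)$ be its Gauss map and let $a=\log|g|\in[-\infty,\infty]$. Then $\bN_3=\tanh a$, and the slope of the tangent plane is $1/\sinh|a|$. The hypotheses have two immediate consequences.
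\begin{enumerate}[(E1)]
\item By (H2) and the convex hull property, $\Sigma$ meets every open ball of radius at most $r_0/2$ in simply connected components.
\item By (H1), near each point of $P-W$ the surface consists of infinitely many graphs that converge smoothly to $P$. Hence a divergent path of finite length in $\Sigma$ ends at a point of $W$ or at height $h_0$.
\end{enumerate}

\begin{lemma}\label{lemflat}
Let $y_k\in\Sigma$ with $t_k=x_3(y_k)\to0$. Suppose that for some $c>0$ we have $|A|\leq1/(ct_k)$ on the intrinsic ball $B_\Sigma(y_k,ct_k)$. Then $|\bN_3(y_k)|\to1$.
\end{lemma}

\begin{proof}
The surfaces $\Sigma_k=t_k^{-1}\big([\Sigma\cap\B(y_k,r_0/2)]-y_k\big)$ have genus zero by (E1). After passing to a subsequence, the sets $t_k^{-1}(W-y_k)$ converge to a set $W_\infty$ with at most one point. By (E1), (E2) and the nonpositive curvature of $\Sigma$, we have $I_\Sigma(q)\geq\min\{r_0/4,\dist(q,W)\}$ at points $q$ of small height. So Theorem~\ref{thmstr} applies to the $\Sigma_k$ in $\R^3-W_\infty$.

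The limit lies in $\{x_3\geq-1\}$, and by (H1) its closure contains the plane $\{x_3=-1\}$. Thus a nonflat leaf cannot be the only leaf. It cannot have infinite genus either, being a multiplicity one limit of surfaces of genus zero. Hence all leaves are horizontal, and each horizontal plane meets $\Delta$ in a countable set.

By the curvature bound, small intrinsic disks around $\vec 0$ in $\Sigma_k$ subconverge smoothly to a disk $S$. If $T_{\vec 0}S$ were not horizontal, $S$ would meet $\{x_3=0\}$ transversely along an arc. This arc would contain a point outside $\Delta$, where the limit tangent plane is horizontal, a contradiction.
\end{proof}

\begin{lemma}\label{lemhel}
Let $y_k\in\Sigma$ with $t_k=x_3(y_k)\to0$ and $|a(y_k)|$ bounded. There are $s_k>0$ with $s_k/t_k\to0$ such that a subsequence of $s_k^{-1}(\Sigma-y_k)$ converges smoothly, with multiplicity one, to a vertical helicoid.
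\end{lemma}

\begin{proof}
Let $s_k$ be the supremum of the numbers $s\leq t_k/4$ such that $|A|\leq1/s$ on $\Sigma\cap\B(y_k,s)$. Lemma~\ref{lemflat} gives $s_k/t_k\to0$. On the rescaled surfaces, $|A|\leq1$ in $\B(1)$ and $|A|\geq\frac12$ somewhere in $\B(2)$. By (E1), Theorem~\ref{thmdisks} applies to the part of $\Sigma$ in a ball around $y_k$ of generic radius between $t_k/3$ and $t_k/2$. The limit is a helicoid or a foliation with one singular line. Let $l$ be the axis of the helicoid or the singular line. We claim that $l$ is vertical.

Fix $\ve>0$ and apply Theorem~\ref{thmext} with $r$ a large fixed multiple of $s_k$. We obtain a $2$-valued graph with gradient at most $\ve$ over an annulus in some plane $\Pi_k$, whose radii are comparable to $s_k$ and to $t_k$. Interior estimates for minimal graphs let us apply Lemma~\ref{lemflat} at a point of this graph whose radius is comparable to $t_k$. Hence any limit $\Pi$ of the directions of the $\Pi_k$ makes an angle at most $\ve$ with the horizontal. On the other hand, the limit of the rescaled graphs contains points arbitrarily far from $l$, and there the tangent planes are almost orthogonal to $l$. So $l$ makes an angle at most $2\ve$ with the vertical. As $\ve$ is arbitrary, the claim follows.

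If the limit were a foliation, it would therefore be horizontal. Since the convergence is smooth in $\B(1)$, this would give $|\bN_3(y_k)|\to1$. So the limit is a vertical helicoid.
\end{proof}

From now on we work in the slab $\{0<x_3<4\de\}$, where $\de\ll r_0$. The symbol $o(1)$ denotes a quantity that tends to zero with $\de$, uniformly over the slab, when all other parameters are fixed. The letters $C,c$ denote positive absolute constants.

\begin{proposition}\label{propcol}
Fix $L\geq10$. For $\de$ small, the following properties hold.
\begin{enumerate}[{\rm (C1)}]
\item The set $\{a=0\}$ is a disjoint union of curves $t\mapsto(\gamma(t),t)$, $0<t<4\de$, with $|\gamma'|=o(1)$. We call them \emph{columns}. As $t\to0$, different columns converge to different points of $W$.
\item Let $-\ell(t)^{-2}$ be the Gaussian curvature at the point $y=(\gamma(t),t)$ of a column. Then $\ell(t)=o(1)\,t$ and $\ell'(t)=o(1)$. In $\B(L)$, the surface $\ell(t)^{-1}(\Sigma-y)$ is a single normal graph, of $C^3$-norm $o(1)$, over a helicoid with curvature $-1$ along the $x_3$-axis.
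\item Let $\varrho(x)$ be the infimum over all columns of $|z(x)-\gamma(x_3)|/\ell(x_3)$. At points of $\Sigma$ where $\varrho\leq L$ or $|a|\leq L$, we have $\varrho=\sinh|a|+o(1)$. In particular, the slope of $\Sigma$ is at most $2/L$ where $\varrho\geq L$.
\end{enumerate}
\end{proposition}

\begin{proof}
On a vertical helicoid, $a$ vanishes transversely along the axis, the curvature is constant along the axis, and the distance to the axis is $\ell\sinh|a|$. So everything except the last sentence of (C1) follows from Lemma~\ref{lemhel} by compactness.

A column has a limit point on $P$, and this point lies in $W$ by (E2). Suppose that two columns have the same limit. Their distance $s_t$ at height $t$ satisfies $s_t/t\to0$ as $t\to0$. By (C2), which holds for arbitrarily large $L$ as $t\to0$, we also have $\ell(t)/s_t\to0$ on both columns. After rescaling by $1/s_t$, the curvature blows up along two different vertical lines. This contradicts Theorem~\ref{thmdisks}.
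\end{proof}

\subsection{Coordinates and periods along a column.}

Fix a column. All our estimates near it are invariant under reflection in a vertical plane, so we may assume that its helicoids are right-handed. By (C2), $\zeta=a+ib=\log g$ is a conformal coordinate on the part of $\Sigma$ along the column where $|a|$ is at most any fixed number, and $b\to-\infty$ at the bottom of the column. Let $\Psi(\zeta)$ be the corresponding parameterization and let $dh=H(\zeta)\,d\zeta$ be the height differential. The Weierstrass representation reads
\begin{equation}\label{eqW}
dz=\tfrac12\big(\ov{g^{-1}dh}-g\,dh\big),\qquad dx_3=\operatorname{Re}dh .
\end{equation}
For the helicoid, $H=-i\ell$, $z=i\ell e^{ib}\sinh a$ and $x_3=\ell b$.

For integers $j$, let $y_j=\Psi(2\pi ij)$ and let $\ell_j$ be the value of $\ell$ at $y_j$. Within any fixed distance of $2\pi ij$ we have $H=-i\ell_j(1+o(1))$. In particular,
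\begin{equation}\label{eqspace}
x_3(y_{j+1})-x_3(y_j)=(2\pi+o(1))\ell_j,\qquad \ell_{j+1}=(1+o(1))\ell_j .
\end{equation}
The \emph{$j$-th turn} of the column is $Q_j=\{|a|\leq2,\ |b-2\pi j|\leq\pi\}$. Define the holomorphic functions
\[
F_\pm(\zeta)=\int_\zeta^{\zeta+2\pi i}g^{\pm1}dh,\qquad f(\zeta)=H(\zeta+2\pi i)-H(\zeta),
\]
and the harmonic map $D_0(\zeta)=\Psi(\zeta+2\pi i)-\Psi(\zeta)$. By~\eqref{eqW},
\begin{equation}\label{eqF}
F_\pm'=e^{\pm\zeta}f,\qquad z\circ D_0=\tfrac12\big(\ov{F_-}-F_+\big),\qquad d(x_3\circ D_0)=\operatorname{Re}(f\,d\zeta).
\end{equation}
The \emph{periods} $F_\pm$ vanish on the helicoid. Hence
\begin{equation}\label{eqE}
E_j:=\max\big\{|F_+|^2+|F_-|^2\ :\ |a|\leq4,\ |b-2\pi j|\leq4\big\}=o(1)\,\ell_j^2 .
\end{equation}
By the Cauchy estimates, $|f|^2\leq CE_j$ when $|a|\leq3$ and $|b-2\pi j|\leq\pi$.

\section{The proof of Theorem~\ref{thmhalf}.}\label{sechalf}

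We will choose a large constant $\Lambda$, then a constant $R_0$ that is large in terms of $\Lambda$, and finally $\de$. The constants $C,c$ do not depend on these choices.

\subsection{The shift map and the vector field $X$.}

Let $y\in\Sigma$ with $|a(y)|\geq1$ and $x_3(y)<2\de$. Follow the vertical ray upward from $y$. Let $Vy$ be the second point of $\Sigma$ after $y$ on this ray, and let $I_y$ be the segment from $y$ to $Vy$. If there is no such point below height $3\de$, then $Vy$ is undefined and $I_y$ ends at height $3\de$.

We have $\varrho\geq\frac12$ on $I_y$. To see this, note that $\varrho(y)>1$. If $I_y$ reaches a point with $\varrho=1$, then by (C2) it meets $\Sigma$ twice more, and hence ends, while $\varrho=1+o(1)$. It follows that $I_y$ meets $\Sigma$ transversely, at points of slope at most $3$. Thus $V$ is a smooth, injective map.

Near a column, for $1\leq|a|\leq\Lambda$, we have
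\[
V(\zeta)=\zeta+2\pi i+\xi(\zeta),\qquad |\xi|+|d\xi|=o(1).
\]
Fix a smooth function $0\leq\kappa(a)\leq1$ that vanishes for $|a|\leq\frac32$ and equals $1$ for $|a|\geq2$. Let $\Sigma_o=\{|a|\geq2,\ x_3<2\de\}$. Define the \emph{shift} $T$ by
\[
T=V\ \text{ on }\Sigma_o,\qquad T(\zeta)=\zeta+2\pi i+\kappa(a)\xi(\zeta)\ \text{ on the turns.}
\]
Let $D(y)=Ty-y\in\R^3$, and let $J$ be the area Jacobian of $T$.

\begin{lemma}\label{lemT}
$T$ is injective. On $Q_j$, the vector $D$ points upward, $|D|\leq7\ell_j$, and $|dD|\leq C\sqrt{E_j}/\ell_j$ with respect to the metric of $\Sigma$.
\end{lemma}

\begin{proof}
On the strip $|a|\leq3$ the map $T$ is $C^1$-close to a translation, so it is injective there. If $Vy$ lies in the image of a turn, then $y$ belongs to this strip by (C2). Since $V$ is injective, so is $T$.

On $Q_j$ we have $D=(2\pi e_3+o(1))\ell_j$. The function $\xi$ is determined by
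\begin{equation}\label{eqxi}
z\big(\Psi(\zeta+2\pi i+\xi)\big)=z\big(\Psi(\zeta+2\pi i)\big)-z(D_0(\zeta)).
\end{equation}
For $\frac12\leq|a|\leq3$, the map $\ell_j^{-1}z\circ\Psi$ and its local inverses have uniformly bounded first and second derivatives. So~\eqref{eqF} gives $|\xi|+|d\xi|\leq C\sqrt{E_j}/\ell_j$ on $Q_j\cap\{|a|\geq1\}$. The derivatives with respect to $\zeta$ of $D_0$ and of $D-D_0=\Psi(\zeta+2\pi i+\kappa\xi)-\Psi(\zeta+2\pi i)$ are therefore at most $C\sqrt{E_j}$. The metric on $Q_j$ is comparable to $\ell_j^2|d\zeta|^2$, and the lemma follows.
\end{proof}

Let $\bn=\pm\bN$ be the upward unit normal at points where $\Sigma$ is not vertical. For almost every $p$ with $0<x_3(p)<2\de$, define
\[
X(p)=\sum_{y\in\Sigma_o,\ p\in I_y}\bn(y),\qquad \tau(p)=2-X_3(p).
\]
Only the two highest points of $\Sigma$ below $p$ can contribute to the sum. Hence $0\leq\tau\leq2$ and
\begin{equation}\label{eqtau}
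|(X_1,X_2)|\leq2\sqrt\tau,\qquad \tau(p)\geq1-|\bN_3(y)|\quad\text{if $y$ is the highest point of $\Sigma$ below $p$.}
\end{equation}
Note that $1-|\bN_3|$ is at least a quarter of the squared slope when the slope is at most $1$. By (E2), $\tau\to0$ as $x_3\to0$ over each point of $P-W$. Finally, define a measure on $\Sigma$ by
\[
\mu=T_*\Big(\tfrac12|\bn\circ T-\bn|^2\,J\,dA\big|_{\Sigma_o}\Big).
\]
Away from the columns, $\mu$ is the distributional divergence of $X$.

\subsection{An integral inequality.}

Let $\eta\colon\R^2\to[0,\de]$ be a smooth function with compact support that is constant on the disk of radius $r_0/4$ around each point of $W$. Set
\[
\psi=(\eta-x_3)_+ .
\]
For a turn $Q_j$, let $\eta_*$ be the constant value of $\eta$ near its column, and let
\[
d_j=(\eta_*-x_3(y_j)+4\ell_j)_+ .
\]
Then $\psi\leq d_j$ on each segment from $y\in Q_j$ to $Ty$. Sums over $j$ will run over the turns of all the columns. Only finitely many columns have turns with $d_j>0$, so by~\eqref{eqspace} and~\eqref{eqE} all sums below are finite. Integrals with no indicated measure are volume integrals over $\{x_3>0\}$.

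\begin{proposition}\label{propbasic}
We have
\begin{equation}\label{eqbasic}
\int\psi^2\,d\mu+2\int\psi\,\big(\tau+\langle\nabla\eta,X\rangle\big)\leq C\sum_j\big(d_j^2E_j+d_j\ell_j^3\big).
\end{equation}
In particular, $\int\psi^2d\mu<\infty$.
\end{proposition}

\begin{proof}
Let $\beta$ be a smooth nondecreasing function with $\beta=0$ on $[0,1]$ and $\beta=1$ on $[2,\infty)$. For small $t>0$ let $\chi=\beta(x_3/t)\psi^2$, and consider the $C^1$ vector field along $\Sigma$
\[
Y=\ov\chi\,D,\qquad \ov\chi(y)=\int_0^1\chi(y+sD(y))\,ds .
\]
On $\Sigma_o$ we have $Y=\big(\int_{I_y}\chi\,dx_3\big)e_3$. We take this as the definition where $T$ is undefined, and there we read all terms containing $\chi\circ T$ as zero. The field $Y$ vanishes above height $\de$.

We first compute $\Div_\Sigma Y$ on $\Sigma_o$. Write $\Sigma$ near $y$ and near $Ty$ as the graphs of $u$ and $\wt u$. Let $q=\sqrt{1+|\nabla u|^2}$, $\wt q=\sqrt{1+|\nabla\wt u|^2}$ and $\phi=\int_u^{\wt u}\chi\,dx_3$. Then $\Div_\Sigma Y\,dA=q^{-1}\langle\nabla u,\nabla\phi\rangle\,dx_1dx_2$. We use the identities
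\[
q^{-1}\langle\nabla u,\nabla\wt u\rangle=\wt q\,\langle\bn,\bn\circ T\rangle-q^{-1},\qquad q^{-1}|\nabla u|^2=q-q^{-1},\qquad J=\wt q/q .
\]
They give
\begin{equation}\label{eqout}
\begin{split}
\Div_\Sigma Y\,dA={}&\big[(\chi\circ T)J-\chi\big]dA-\tfrac12(\chi\circ T)\,|\bn\circ T-\bn|^2J\,dA\\
&-\Big(\int_{I_y}\langle\nabla\chi,\bn(y)\rangle\,dx_3\Big)dx_1dx_2 .
\end{split}
\end{equation}

On a turn $Q_j$, the expansion of the area element gives $\Div_\Sigma D=J-1+O(|dD|^2)$. By Lemma~\ref{lemT},
\begin{equation}\label{eqin}
\Div_\Sigma Y=(\chi\circ T)J-\chi+O\big(d_j^2E_j/\ell_j^2\big)+O\big(\ell_j\sup|\nabla\chi|\big),
\end{equation}
where the supremum is over the segments from $y\in Q_j$ to $Ty$. The area of $Q_j$ is at most $C\ell_j^2$. We have $|\nabla\chi|\leq2d_j$ on these segments, apart from a term $O(1/t)$ that is present only if $x_3(y_j)\leq3t$. The total contribution of that term is $O(t^{-1}\sum_{x_3(y_j)\leq3t}\ell_j^3)=O(t^2)$.

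Next we check that $\int_\Sigma\Div_\Sigma Y\,dA=0$. By (E2), the support of $Y$ is compact outside any neighborhood of $W$. Let $p\in W$ and $s\ll t$. A point $y\in\B(p,s)$ with $Y(y)\neq0$ lies in $\Sigma_o$, and $I_y$ reaches height $t$. There are at most two such points on each vertical line, so they form a set of area at most $Cs^2$. On this set $Y$ and $\Div_\Sigma Y$ are bounded. We can therefore cut $Y$ off near $p$ with an error that tends to zero with $s$, and the claim follows from the minimality of $\Sigma$.

Since $T$ is injective, $\int(\chi\circ T)J\,dA\leq\int\chi\,dA$. The last term in~\eqref{eqout} integrates to $-\int\langle\nabla\chi,X\rangle$, and $\int\partial_3\chi=0$. Hence integrating~\eqref{eqout} and~\eqref{eqin} gives
\[
\int\chi\,d\mu+\int\langle\nabla\chi,X-2e_3\rangle\leq C\sum_j\big(d_j^2E_j+d_j\ell_j^3\big)+O(t^2).
\]
The second integral equals
\[
2\int\beta(x_3/t)\,\psi\,\big(\tau+\langle\nabla\eta,X\rangle\big)-\frac1t\int\beta'(x_3/t)\,\psi^2\tau .
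\]
The last term tends to zero with $t$, because $\tau$ is bounded and tends to zero over $P-W$. Letting $t\to0$ proves the proposition.
\end{proof}

\subsection{The sheets that leave a turn.}\label{subsheets}

Our goal is to absorb the right-hand side of~\eqref{eqbasic} into the left-hand side. Call a turn \emph{regular} if $d_j\geq R_0\ell_j$. In this subsection and the next one we fix a regular turn, and we translate and rescale so that $y_j=\vec0$ and $\ell_j=1$. We write $d=d_j\geq R_0$ and $\rho=|z|$. We consider the half $a>0$ of the helicoidal region; the half $a<0$ is treated in the same way. We normalize the polar angle so that $\theta=b-2\pi j+o(1)$ in the helicoidal region. Let $\ve_0\leq\frac1{100}$ be a small absolute constant, to be fixed in the next two proofs.

\begin{lemma}\label{lemsheet}
There are absolute constants $\rho_0>1$ and $c_0<\frac1{100}$ such that the following holds with $R=c_0d$. The half $a>0$ continues in $\Sigma_o$ as a multivalued graph $u(\rho,\theta)$ over $\{\rho_0\leq\rho\leq2R,\ |\theta|\leq10\pi\}$, with $|\nabla u|\leq\ve_0$ and $|u|\leq\rho/2$. For $|\theta|\leq8\pi$, the shift $T$ corresponds to $\theta\mapsto\theta+2\pi$, and the separation $w=u(\rho,\theta+2\pi)-u(\rho,\theta)$ satisfies
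\begin{equation}\label{eqw}
|\nabla w|\leq\rho^{-19/20}.
\end{equation}
\end{lemma}

\begin{proof}
We first recall the gradient estimate for the separation, cf.~\cite[Proposition II.2.12]{cm21}. If $m$ is large and $\ve_0$ is small, every minimal multivalued graph over $\{e^{-m}\leq\rho/\rho_*\leq e^m,\ |\theta|\leq m\}$ with $|\nabla u|\leq\ve_0$ and $w>0$ satisfies
\begin{equation}\label{eqharnack}
\rho|\nabla w|\leq w/20\qquad\text{for }\rho=\rho_*,\ |\theta|\leq8\pi .
\end{equation}
Otherwise, by the Harnack inequality, normalized separations would converge to a nonconstant positive harmonic function on the universal cover of $\C-\{0\}$, which is conformally $\C$.

Let $\rho'=100m/\ve_0$, and consider the conical region $\cC=\{\rho'\leq\rho\leq d,\ |x_3|\leq\rho\}$. By (C1), $\cC$ contains no point of $W$. By (C1) and (C2), $\varrho\geq\rho'/2$ on the part of $\cC$ above $P$. So the slope of $\Sigma$ in $\cC$ is at most $4/\rho'\leq\ve_0$, by (C3).

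Over the circle $\rho=\rho'$, property (C2) provides the graph $u$ for $|\theta|\leq m$, with $|u|\leq m+1$. Continue it along the radial rays. By the slope bound it remains in $\{|x_3|\leq\rho/2\}$, and by (E2) the continuation exists up to $\rho=d$. The vertical segment between the sheets at $\theta$ and $\theta+2\pi$ lies in $\cC$, where $\Sigma$ is transverse to it. So the number of points of $\Sigma$ inside this segment does not depend on $\rho$, and it is one for $\rho=\rho'$. This identifies $T$.

Put $\rho_0=e^m\rho'$ and $c_0=e^{-m}/2$. Then~\eqref{eqharnack} holds for $\rho_0\leq\rho\leq2R$. Since $w\leq7$ at $\rho=\rho_0$ by (C2), we obtain $w\leq7\rho^{1/20}$, and~\eqref{eqw} follows.
\end{proof}

We take $R_0$ so large that $R\geq100\rho_0$. Let
\[
\nu=\max\{|\nabla u|\ :\ R/8\leq\rho\leq R,\ |\theta|\leq4\pi\}.
\]

\begin{lemma}\label{lemdecay}
For $\rho_0\leq\rho\leq R$ and $|\theta|\leq4\pi$,
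\begin{equation}\label{eqdecay}
|\nabla u|\leq C\omega(\rho),\qquad\text{where}\quad\omega(\rho)=\rho^{-9/10}+\nu\,(R/\rho)^{1/20}.
\end{equation}
Furthermore,
\begin{equation}\label{eqgain}
\nu^3R^3\leq C\int_{\B(d/4)}\tau .
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi=u_{x_1}-iu_{x_2}$, and let $S$ be the maximum of $|\varphi|/\omega$ on the region in~\eqref{eqdecay}. If $\rho\leq8\rho_0$ or $\rho\geq R/8$, then clearly $|\varphi|\leq C\omega$. Now let $z_0$ have polar coordinates with $8\rho_0\leq|z_0|\leq R/8$ and $|\theta_0|\leq\pi$. We apply the Cauchy--Pompeiu formula at $z_0$ to the slit annulus
\[
U=\{2\rho_0<\rho<R/2,\ |\theta-\theta_0|<\pi\}.
\]
The inner and outer circles contribute at most $C/|z_0|$ and $C\nu$. The two sides of the slit together contribute at most
\[
C\int_0^\infty\frac{s^{-19/20}}{s+|z_0|}\,ds\leq C|z_0|^{-19/20},
\]
by~\eqref{eqw}. The minimal surface equation and interior estimates give, on $U$,
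\[
|\ov\partial\varphi|\leq C'|\nabla u|^2|\nabla^2u|\leq C'\ve_0^2\,S\,\omega(\rho)/\rho .
\]
Here and below $C'$ denotes constants that do not depend on $\ve_0$, $m$ or $\rho_0$. For $0<\alpha<1$, the integral over $\C$ of $|z|^{-1-\alpha}|z-z_0|^{-1}$ is a finite multiple of $|z_0|^{-\alpha}$. So the area term is at most $C'\ve_0^2S\omega(|z_0|)$.

By~\eqref{eqw}, the values of $\varphi$ for $|\theta|\leq4\pi$ differ from those for $|\theta|\leq\pi$ by at most $2\omega$. Altogether $S\leq C+C'\ve_0^2S$. We fix $\ve_0$ with $C'\ve_0^2\leq\frac12$, and~\eqref{eqdecay} follows.

To prove~\eqref{eqgain}, let $U'$ be the disk of radius $R/32$ centered at a point where the maximum $\nu$ is attained. Interior estimates give $\int_{U'}|\nabla u|^2\geq c\nu^2R^2$. Let $x\in U'$ and $0<s<c_1\nu R$, where $c_1$ is small. As in the proof of Lemma~\ref{lemsheet}, the highest point of $\Sigma$ below $(x,u(x)+s)$ lies on a graph $v\geq u$ with gradient at most $\ve_0$ over the disk of radius $R/32$ around $x$. The Harnack inequality and gradient estimate for $v-u$ give $|\nabla v-\nabla u|(x)\leq Cs/R\leq Cc_1\nu$. By~\eqref{eqtau},
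\[
\tau(x,u(x)+s)\geq\tfrac18|\nabla u(x)|^2-Cc_1^2\nu^2 .
\]
Integrating in $x$ and $s$, with $c_1$ a sufficiently small absolute constant, gives~\eqref{eqgain}.
\end{proof}

\subsection{The estimate for the periods.}

Let $\rho_1=e^{\Lambda/2}$, where $\Lambda$ is so large that $\rho_1\geq\rho_0$. In the original scale, write $\rho=|z-z(y_j)|$ and define
\begin{align*}
Z_j&=\{\rho\leq e^{\Lambda+1}\ell_j,\ |x_3-x_3(y_j)|\leq2\Lambda\ell_j\},\\
\cC_j&=\{\rho_1\ell_j\leq\rho\leq d_j/4,\ |x_3-x_3(y_j)|\leq\rho\},\qquad B_j=\B(y_j,d_j/4).
\end{align*}

\begin{proposition}\label{propper}
If $R_0$ is large in terms of $\Lambda$, and $\de$ is small, then every regular turn satisfies
\begin{equation}\label{eqper}
E_j\leq\frac{C}{\Lambda^2}\Big(\mu(Z_j)+\sum_{|i-j|\leq\Lambda}E_i\Big)+C\int_{\cC_j}\Big(\frac{\ell_j}{\rho}\Big)^{3/2}d\mu+\frac1\Lambda\Big(\frac{\ell_j^3}{d_j}+\frac{\ell_j}{d_j^2}\int_{B_j}\tau\Big),
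\end{equation}
where $i$ runs over turns of the same column.
\end{proposition}

\begin{proof}
The inequality is scale invariant, so we keep the normalization $y_j=\vec0$, $\ell_j=1$. We estimate $F_-$ using the half $a>0$. The estimate for $F_+$ is the same, with the half $a<0$ and the form $g\,dh$.

\medskip\noindent{\it Step 1: The periods are almost constant in the helicoidal region.}
On the set $\{2\leq|a|\leq\Lambda,\ |b-2\pi j|\leq\Lambda\}$, the metric of $\Sigma$ is comparable to $e^{2|a|}|d\zeta|^2$, and $J=1+o(1)$. Since $g(T\zeta)=e^{\xi}g(\zeta)$, we have $|\bn\circ T-\bn|\geq ce^{-|a|}|\xi|$. The image of this set under $T$ lies in $Z_j$. Hence the integral over this set satisfies
\begin{equation}\label{eqxiL2}
\int|\xi|^2\,da\,db\leq C\mu(Z_j).
\end{equation}
By~\eqref{eqxi}, the harmonic function $z\circ D_0$ satisfies $|z\circ D_0|\leq Ce^{|a|}|\xi|$ on the same set. By~\eqref{eqF}, $e^{|a|}|f|\leq C|d(z\circ D_0)|$. The interior gradient estimate therefore gives
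\[
|f(\zeta)|^2\leq C\int_{|\zeta'-\zeta|<1}|\xi(\zeta')|^2\qquad\text{for }3\leq|a|\leq\Lambda-1,\quad|b-2\pi j|\leq\Lambda-1 .
\]
For $|a|\leq3$ we use instead the bound for $f$ stated after~\eqref{eqE}. It follows that
\begin{equation}\label{eqPhi}
\Phi^2:=\int_{|a|,\,|b-2\pi j|\leq\Lambda-1}|f|^2\,da\,db\leq C\Big(\mu(Z_j)+\sum_{|i-j|\leq\Lambda}E_i\Big).
\end{equation}
The mean value inequality on disks of radius $\Lambda/4$ gives $|f|\leq C\Phi/\Lambda$ on the rectangle
\[
\mathcal R=\{-4\leq a\leq\tfrac\Lambda2+2,\ |b-2\pi j|\leq4\}.
\]
Since $F_-'=e^{-\zeta}f$ and $e^{-a}$ is integrable on $[-4,\infty)$,
\begin{equation}\label{eqosc}
|F_-(\zeta)-F_-(\zeta')|\leq C\Phi/\Lambda\qquad\text{for }\zeta,\zeta'\in\mathcal R .
\end{equation}

\medskip\noindent{\it Step 2: Transporting the period along the sheet.}
On the graph of $u$, the function $k=1/g$ is a smooth function of $\nabla u$ that vanishes when $\nabla u=0$. Solving~\eqref{eqW} for the closed form $g^{-1}dh$ gives
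\[
g^{-1}dh=-2\,\frac{k^2\,dz+|k|^4\,d\bar z}{1-|k|^4}.
\]
Thus its coefficients are smooth functions of $\nabla u$ that vanish to second order. Let $\Pi(\rho,\theta)$ be the integral of $g^{-1}dh$ along the circular arc from $(\rho,\theta)$ to $(\rho,\theta+2\pi)$. Since the form is closed, $\partial_\rho\Pi$ is the difference of its radial components at the two ends of the arc. Therefore
\begin{equation}\label{eqPi}
|\Pi|\leq C\rho\,\max|\nabla u|^2,\qquad|\partial_\rho\Pi|\leq C\,|\nabla w|\,\max|\nabla u|,
\end{equation}
where the maxima are taken over the arc.

Let $U_1=\{\rho_1\leq\rho\leq2\rho_1,\ 0\leq\theta\leq1\}$. This is a subset of $\mathcal R$ on which $a\geq\Lambda/2$, and the measures $d\log\rho\,d\theta$ and $da\,db$ are comparable on it. Let $\ov\Pi$ be the average of $|\Pi|$ over $U_1$. At a point $\zeta'\in U_1$, the arc that defines $\Pi$ ends at $\zeta'+2\pi i+\xi(\zeta')$. So
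\[
|F_-(\zeta')-\Pi(\zeta')|\leq Ce^{-\Lambda/2}|\xi(\zeta')| .
\]
We average over $U_1$ and use~\eqref{eqxiL2} and~\eqref{eqosc}. This gives
\begin{equation}\label{eqFminus}
\max_{\mathcal R}|F_-|^2\leq C\big(\Lambda^{-2}\Phi^2+e^{-\Lambda}\mu(Z_j)+\ov\Pi^{\,2}\big).
\end{equation}

To estimate $\ov\Pi$, put
\[
\ov\nu=\max\{\nu R^{1/20},\,R^{-9/10}\},\qquad R'=\ov\nu^{\,-10/9}\leq R .
\]
We claim that
\begin{equation}\label{eqPibar}
\ov\Pi^{\,2}\leq C\,\ov\nu^{\,16/9}+C\int_{\cC_j}\rho^{-3/2}\,d\mu .
\end{equation}
Suppose first that $R'<2\rho_1$. The slope over $\rho_1\leq\rho\leq2\rho_1$ is at most $2/\rho_1$, so~\eqref{eqPi} gives $\ov\Pi^{\,2}\leq C\rho_1^{-2}\leq C(R')^{-8/5}=C\,\ov\nu^{\,16/9}$.

Suppose now that $R'\geq2\rho_1$. By~\eqref{eqdecay}, $|\nabla u|\leq C\rho^{-9/10}$ for $\rho\leq R'$. Integrating~\eqref{eqPi} inward from $R'$ gives
\[
\ov\Pi\leq C(R')^{-4/5}+C\int_0^1\!\!\int_{\rho_1}^{R'}\rho^{-9/10}|\nabla w|\,d\rho\,d\theta .
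\]
Since $\rho^{-13/10}$ is integrable at infinity, the Cauchy--Schwarz inequality bounds the square of the double integral by $C\iint\rho^{-3/2}|\nabla w|^2\,\rho\,d\rho\,d\theta$. On the graph of $u$ we have $|\nabla w|\leq C|\bn\circ T-\bn|$, and $T$ maps the part under consideration into $\cC_j$. This proves~\eqref{eqPibar}.

\medskip\noindent{\it Step 3: The remaining term is controlled by $\tau$.}
By the inequality between weighted geometric and arithmetic means,
\[
\nu^{16/9}=R^{-5/27}\,(R\nu^3)^{16/27}(R^{-1})^{11/27}\leq R^{-5/27}\big(R\nu^3+R^{-1}\big).
\]
Since $\frac5{27}-\frac4{45}=\frac{13}{135}$, it follows from~\eqref{eqgain} that
\[
\ov\nu^{\,16/9}\leq R^{-8/5}+R^{4/45}\nu^{16/9}\leq2R^{-13/135}\big(R^{-1}+R\nu^3\big)\leq CR_0^{-13/135}\Big(\frac1d+\frac1{d^2}\int_{B_j}\tau\Big).
\]
For $R_0$ large in terms of $\Lambda$, this inequality together with~\eqref{eqPhi}, \eqref{eqFminus} and~\eqref{eqPibar} gives~\eqref{eqper}.
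\end{proof}

\subsection{The end of the proof.}

\begin{lemma}\label{lemsum}
For $\Lambda$ large, $R_0$ large and $\de$ small, chosen in this order and independently of $\eta$,
\[
\sum_j\big(d_j^2E_j+d_j\ell_j^3\big)\leq\frac C\Lambda\Big(\int\psi^2d\mu+\int\psi\,\tau\Big).
\]
\end{lemma}

\begin{proof}
Consider the layers
\[
\{2\ell_j\leq\rho\leq\rho_1\ell_j,\ \ 4\ell_j\leq x_3(y_j)-x_3\leq5\ell_j\}.
\]
They are pairwise disjoint by~\eqref{eqspace}. On the $j$-th layer we have $\psi\geq d_j$, and also $\tau\geq c(\ell_j/\rho)^2$ by (C2) and~\eqref{eqtau}. The integral of $\psi\tau$ over this layer is therefore at least $c\Lambda d_j\ell_j^3$, and
\begin{equation}\label{eqcore}
\sum_jd_j\ell_j^3\leq\frac C\Lambda\int\psi\,\tau .
\end{equation}
If a turn is not regular, then~\eqref{eqE} gives $d_j^2E_j\leq o(1)R_0\,d_j\ell_j^3\leq d_j\ell_j^3$.

We now multiply~\eqref{eqper} by $d_j^2$ and sum over the regular turns. We may assume that $R_0\geq100\Lambda$. Then $d_j/2\leq\psi\leq2d_j$ on $Z_j\cup\cC_j\cup B_j$, and $d_j\leq2d_i$ for $|i-j|\leq\Lambda$. The sets that belong to different columns are disjoint. For a single column, we use the following consequence of~\eqref{eqspace}: if some turns have heights in an interval of length $s$ and satisfy $\ell_j\leq s$, then the sum of their $\ell_j$ is at most $Cs$. Every point $x$ then has these three properties.
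\begin{enumerate}[(O1)]
\item It lies in at most $C\Lambda$ of the sets $Z_j$.
\item The sum of $(\ell_j/\rho)^{3/2}$ over the $j$ with $x\in\cC_j$ is at most $C\rho_1^{-1/2}\leq C/\Lambda$. Indeed, let $r$ be the horizontal distance from $x$ to the column. For each such $j$, (C1) gives $\rho=(1+o(1))r$. So the height of $y_j$ is within $2r$ of $x_3(x)$, and the sum is at most $C\rho_1^{-1/2}r^{-1}\sum\ell_j\leq C\rho_1^{-1/2}$.
\item The sum of $\ell_j$ over the $j$ with $x\in B_j$ is at most $C\psi(x)$.
\end{enumerate}
Adding the contribution of the turns that are not regular, we obtain
\[
\sum_jd_j^2E_j\leq\frac C\Lambda\Big(\int\psi^2d\mu+\sum_jd_j^2E_j+\int\psi\,\tau\Big)+C\sum_jd_j\ell_j^3 .
\]
The sum on the left is finite, so for $\Lambda$ large its copy on the right can be absorbed. The lemma now follows from~\eqref{eqcore}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmhalf}]
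By Proposition~\ref{propbasic} and Lemma~\ref{lemsum}, for $\Lambda$ large the right-hand side of~\eqref{eqbasic} is at most the finite number $\int\psi^2d\mu+\int\psi\tau$. Using~\eqref{eqtau}, we get
\[
\int\psi\,\tau\leq-2\int\psi\,\langle\nabla\eta,X\rangle\leq4\int\psi\,|\nabla\eta|\sqrt\tau .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eqfinal}
\int(\eta-x_3)_+\,\tau\leq16\int(\eta-x_3)_+|\nabla\eta|^2=8\int_{\R^2}\eta^2|\nabla\eta|^2 .
\end{equation}

It remains to choose $\eta$. Let $G\colon\R^2\to\R^2$ be a smooth map with bounded differential which is the identity outside the disks of radius $r_0/2$ around the points of $W$, maps each of these disks into itself, and collapses the concentric disk of radius $r_0/4$ to its center. For $s$ large, let $\eta_s\colon\R^2\to[0,\de]$ be a smooth logarithmic cutoff, with $\eta_s=\de$ for $|z|\leq s$, $\eta_s=0$ for $|z|\geq s^2$, and $|\nabla\eta_s|\leq2\de/(|z|\log s)$. Then $\eta=\eta_s\circ G$ is admissible. As $s\to\infty$, it tends to $\de$ locally uniformly, and its Dirichlet integral tends to zero.

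By~\eqref{eqfinal}, $\tau=0$ almost everywhere in $\{0<x_3<\de\}$. By~\eqref{eqtau}, $|\bN_3|=1$ at every point of $\Sigma\cap\{x_3<\de\}$ where the tangent plane is not vertical. Such points are dense by (C1). So $\Sigma\cap\{x_3<\de\}$ is horizontal everywhere, and by properness it is a union of planes.
\end{proof}

\section{The proofs of Theorems~\ref{thmmain} and~\ref{thmcomp}.}\label{secmain}

\begin{proposition}\label{propflat}
Let $M_n$ be a uniformly locally simply connected sequence of embedded surfaces, minimal for metrics that converge on compact sets to the flat metric of $\R^3$. Suppose that the $M_n$ converge to a minimal lamination $\cL$ outside a closed set $\Delta$. Assume that $\cL$ has a flat leaf, that the closures of the flat leaves are horizontal planes whose union contains $\Delta$, and that in each of these planes the points of $\Delta$ are uniformly separated. Then every leaf of $\cL$ is flat.
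\end{proposition}

\begin{proof}
The union of the planes in the statement is closed. Suppose that there is a nonflat leaf $L$. It lies in a component $\Omega$ of the complement of these planes. This component is an open slab or halfspace, it is disjoint from $\Delta$, and it contains no flat leaf. Let $W=\Delta\cap\partial\Omega$, which is a closed discrete set. We verify the hypotheses of Theorem~\ref{thmhalf}.

\medskip\noindent{\it Step 1: $\cL\cap\Omega$ is properly embedded in $\Omega$, and the convergence to it has multiplicity one.}
Otherwise, along a subsequence, two different sheets of $M_n$ converge near some point to a leaf $L'\subset\Omega$. These sheets continue as disjoint normal graphs over larger and larger domains in the universal cover of $L'$. Their normalized difference converges to a positive Jacobi function, so this cover is stable. Schoen's estimate~\cite{sc3} gives $|A|\leq C/\dist(\cdot,W)$ on $L'$. By Theorem~\ref{thmrem}, the closure of $L'$ is a minimal lamination of $\R^3$. Its leaf that contains $L'$ does not touch $\partial\Omega$, by the maximum principle. So $L'$ is complete with stable universal cover, and it is a plane by~\cite{fs1}. This is a contradiction.

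\medskip\noindent{\it Step 2: Small simple closed curves in $L$ bound disks in $L$.}
Let $\alpha\subset L$ be a simple closed curve that lies in an open ball of the radius $r_0$ given by Definition~\ref{defulsc}. By Step~1 it lifts to simple closed curves $\alpha_n\subset M_n$, and these bound disks $D_n\subset M_n$ in that ball. The squared Euclidean distance to any fixed point is convex on this ball for the $n$-th metric, when $n$ is large. So any open Euclidean ball that contains $\alpha$ contains $D_n$ for $n$ large. The intersection of finitely many such balls has compact closure in $\Omega$. By Step~1, $D_n$ therefore projects normally into $L$. Thus $\alpha$ is contractible in $L$, and it bounds a disk there. This disk lies in the convex hull of $\alpha$.

\medskip\noindent{\it Step 3: $\ov L$ contains a boundary plane of $\Omega$.}
If $\ov L$ contains a point of $\partial\Omega-W$, then it contains the whole plane through that point, because the closure of a leaf is a union of leaves. So suppose that $\ov L\cap\partial\Omega\subset W$, and let $p$ be a point of this intersection. We may assume that $x_3(p)=0$ and that $x_3>0$ on $\Omega$. For $r$ small, $L\cap\partial\B(p,r)$ is compact, so $x_3\geq m_0$ on it for some $m_0>0$. For every $\ve>0$, the function $x_3-\ve\log(|x-p|/r)$ is superharmonic on $L\cap\ov\B(p,r)$ and tends to $+\infty$ at $p$. Hence it is at least $m_0$. Letting $\ve\to0$ contradicts $p\in\ov L$.

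So $\ov L\cap\partial\Omega$ would be empty, and $L$ would be properly embedded in $\R^3$. Since $L$ is nonflat and lies in a halfspace, this contradicts~\cite{hm10}.

\medskip
After a rigid motion, the plane found in Step~3 is $P=\{x_3=0\}$, and $L$ lies above it. By Steps~1--3, Theorem~\ref{thmhalf} applies to $\Sigma=L\cap\{x_3<h_0\}$ for small $h_0$, with singular set $W\cap P$. Hence $L$ contains a horizontal plane, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Proposition~\ref{propflat} shows that item~6 of Theorem~\ref{thmsource} cannot occur.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcomp}]
The sequence has locally positive injectivity radius in $\R^3$, so Theorem~\ref{thmstr} applies with $W=\emptyset$. If the limit $\cL$ has a single leaf and this leaf is nonflat, then $\Delta=\emptyset$ and item~2 holds. If $\cL$ is empty, item~1 holds. In the remaining case $\cL$ has a flat leaf. The closures of the flat leaves are parallel planes, which we take to be horizontal.

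We use two facts from the local theory of embedded minimal disks, recorded as (D1) and (D2) in~\cite[Section 4.3]{mpr14}. First, for each $p\in\Delta$, the part of $\Delta$ in a ball $\B(p,cr_0)$ lies in a vertical double cone with vertex $p$; see~\cite[Corollary I.1.9]{cm23}. So the points of $\Delta$ in each horizontal plane are uniformly separated, and Proposition~\ref{propflat} shows that $\ov\cL$ is a lamination by horizontal planes. If $\Delta=\emptyset$, then item~1 holds.

Second, if $\ov\cL$ is a lamination near $p\in\Delta$, then it is a foliation near $p$, and $\Delta$ is locally a $C^{1,1}$ arc through $p$ orthogonal to the leaves; see~\cite{me25}. Thus the closed set $\Delta$ is locally a vertical segment, and so it is a locally finite union of vertical lines. If $\Delta\neq\emptyset$, every horizontal plane meets $\Delta$ and hence belongs to $\ov\cL$. This is item~3.
\end{proof}

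\begin{remark}
The logarithmic cutoff in~\eqref{eqfinal} uses the whole plane, and it needs one value of $\de$ over the whole plane. Some global hypothesis is necessary, since Colding and Minicozzi~\cite{cm28} constructed embedded minimal disks in a ball whose limit spirals into a flat disk. In~\cite{cm25} the radius $r_0$ of Definition~\ref{defulsc} is allowed to depend on a compact set. We do not know whether Theorem~\ref{thmcomp} holds for unbounded genus under that weaker hypothesis. This question does not affect Theorem~\ref{thmmain}, where the radius is uniform.
\end{remark}

\section{Applications.}\label{secapp}

The first application says that, for surfaces without small topology, curvature bounds near one nonflat point propagate to every distance.

\begin{corollary}\label{corprop}
Given $0<k_1\leq k_2$ and $R>0$, there are constants $R^*,C^*$ with the following property. Let $M\subset\ov\B(R^*)$ be a compact, embedded minimal surface of any genus, with $\partial M\subset\partial\B(R^*)$, that meets every unit ball contained in $\B(R^*)$ in disks. Suppose that $\vec0\in M$, that $|A|(\vec0)\geq k_1$, and that $|A|\leq k_2$ on $M\cap\B(1)$. Then both the area of $M\cap\B(R)$ and the supremum of $|A|$ on $M\cap\B(R)$ are at most $C^*$.
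\end{corollary}

\begin{proof}
Otherwise there is a sequence of counterexamples with $R^*=C^*=n$. By the hypotheses near $\vec0$, the limit given by Theorem~\ref{thmcomp} has a nonflat leaf. So item~2 of that theorem holds, and it gives uniform bounds for curvature and area in $\B(R)$, a contradiction.
\end{proof}

\begin{corollary}\label{cordich}
Let $M\subset\R^3$ be a complete, embedded minimal surface with positive injectivity radius. If $q_n\in M$ and $|A|(q_n)\to\infty$, then a subsequence of the translated surfaces $M-q_n$ converges to a minimal parking garage structure. In particular, $M$ has bounded curvature if there are $R,\ve>0$ such that every ball of radius $R$ contains a ball of radius $\ve$ disjoint from $M$.
\end{corollary}

\begin{proof}
By~\cite[Theorems 2 and 13]{mr13}, $M$ is properly embedded and meets all balls of some fixed radius in disks. Apply Theorem~\ref{thmcomp} to $(M-q_n)\cap\ov\B(R_n)$ for generic radii $R_n\to\infty$. The curvature blows up at $\vec0$, so item~3 holds. In particular, the translated surfaces become dense in every fixed ball, which proves the last statement.
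\end{proof}

\begin{thebibliography}{99}

\bibitem{cm26}
T.~H. Colding and W.~P. Minicozzi~II.
Multivalued minimal graphs and properness of disks.
{\em Int. Math. Res. Not.}, 21:1111--1127, 2002.

\bibitem{cm28}
T.~H. Colding and W.~P. Minicozzi~II.
Embedded minimal disks: proper versus nonproper---global versus local.
{\em Trans. Amer. Math. Soc.}, 356:283--289, 2004.

\bibitem{cm21}
T.~H. Colding and W.~P. Minicozzi~II.
The space of embedded minimal surfaces of fixed genus in a $3$-manifold I; Estimates off the axis for disks.
{\em Ann. of Math.}, 160:27--68, 2004.

\bibitem{cm22}
T.~H. Colding and W.~P. Minicozzi~II.
The space of embedded minimal surfaces of fixed genus in a $3$-manifold II; Multi-valued graphs in disks.
{\em Ann. of Math.}, 160:69--92, 2004.

\bibitem{cm23}
T.~H. Colding and W.~P. Minicozzi~II.
The space of embedded minimal surfaces of fixed genus in a $3$-manifold IV; Locally simply connected.
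{\em Ann. of Math.}, 160:573--615, 2004.

\bibitem{cm35}
T.~H. Colding and W.~P. Minicozzi~II.
The Calabi-Yau conjectures for embedded surfaces.
{\em Ann. of Math.}, 167:211--243, 2008.

\bibitem{cm25}
T.~H. Colding and W.~P. Minicozzi~II.
The space of embedded minimal surfaces of fixed genus in a $3$-manifold V; Fixed genus.
{\em Ann. of Math.}, 181:1--153, 2015.

\bibitem{cmdist}
T.~H. Colding and W.~P. Minicozzi~II.
Distance between minimal surfaces and flows.
Preprint, arXiv:2605.10589.

\bibitem{fs1}
D.~Fischer-Colbrie and R.~Schoen.
The structure of complete stable minimal surfaces in $3$-manifolds of nonnegative scalar curvature.
{\em Comm. Pure Appl. Math.}, 33:199--211, 1980.

\bibitem{hm10}
D.~Hoffman and W.~H. Meeks~III.
The strong halfspace theorem for minimal surfaces.
{\em Invent. Math.}, 101:373--377, 1990.

\bibitem{me25}
W.~H. Meeks~III.
Regularity of the singular set in the Colding-Minicozzi lamination theorem.
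{\em Duke Math. J.}, 123:329--334, 2004.

\bibitem{mpr10}
W.~H. Meeks~III, J.~P\'erez, and A.~Ros.
Local removable singularity theorems for minimal laminations.
{\em J. Differential Geom.}, 103:319--362, 2016.

\bibitem{mpr14}
W.~H. Meeks~III, J.~P\'erez, and A.~Ros.
The local picture theorem on the scale of topology.
{\em J. Differential Geom.}, 109:509--565, 2018. arXiv:1505.06761.

\bibitem{mpr11}
W.~H. Meeks~III, J.~P\'erez, and A.~Ros.
Structure theorems for singular minimal laminations.
{\em J. Reine Angew. Math.}, 763:271--312, 2020. arXiv:1602.03197.

\bibitem{mr8}
W.~H. Meeks~III and H.~Rosenberg.
The uniqueness of the helicoid.
{\em Ann. of Math.}, 161:727--758, 2005.

\bibitem{mr13}
W.~H. Meeks~III and H.~Rosenberg.
The minimal lamination closure theorem.
{\em Duke Math. J.}, 133:467--497, 2006.

\bibitem{pe}
J.~P\'erez.
Minimal surfaces of finite genus: classification, dynamics and laminations.
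Preprint, arXiv:2510.12319.

\bibitem{sc3}
R.~Schoen.
Estimates for stable minimal surfaces in three dimensional manifolds.
In {\em Seminar on Minimal Submanifolds}, volume 103 of Ann. of Math. Studies. Princeton University Press, 1983.

\end{thebibliography}
\end{document}
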